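\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newcommand{\Par}[1]{\vspace{6pt}\noindent\refstepcounter{equation}\textbf{(\theequation) #1}}
\newcounter{spar}[section]
\newcommand{\spara}[1]{\refstepcounter{spar}\vskip 1em\noindent\textbf{\Alph{spar}. #1}}
\newcommand{\pf}{\noindent{\sl Proof:} }
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\YY}{\mathbb Y}
\newcommand{\SSS}{\mathbb S}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Rc}{\mathcal R}
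\newcommand{\Yc}{\mathcal Y}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Es}{\mathsf E}
\newcommand{\Ls}{\mathsf L}
\newcommand{\ba}{\mathbf a}
\newcommand{\by}{\mathbf y}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vt}{\vartheta}

\title{Canonical bases on moduli of local systems\\ and microlocal sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction.}

The purpose of this paper is to construct a basis, invariant under the mapping class group, in the ring of functions on the moduli space of $G$-local systems on a closed surface, for any reductive group $G$. The same construction applies to microlocal sheaves on a large class of nodal curves.

\Par{Functions on moduli of local systems.}
Let $C$ be a closed oriented surface of genus $g\geq 2$, and $X$ a connected component of its $G$-character variety. For $G=SL_2$ the ring $\Oc(X)$ has a basis formed by the multicurves on $C$. This basis is permuted by the mapping class group. It is also compatible with behaviour at infinity: a measured lamination defines a valuation, and the order of pole of a linear combination of multicurves is the largest of their intersection numbers with the lamination \cite{MS}. For groups of rank two, bases are given by non-elliptic webs \cite{SW}.

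Fock and Goncharov \cite{FG} conjectured that invariant bases exist for every $G$ when the surface has punctures, and in most cases such bases have been obtained from cluster theory \cite{GHKK,GS}. That construction starts from an ideal triangulation, which a closed surface does not have. For closed surfaces and groups of higher rank we know of no earlier invariant basis.

\Par{Microlocal sheaves.}
Bezrukavnikov and Kapranov \cite{BK} extended the notion of a local system to nodal curves. Their moduli spaces include the twisted character varieties and the multiplicative quiver varieties of \cite{CBS}. In \cite[\S 7B,C]{BK} they ask how these spaces fit into mirror symmetry and cluster theory. In both theories a distinguished basis of functions plays a central role. We treat the curves all of whose components have genus at least two.

\Par{The result.}
In both cases $X$ has a natural volume form $\Omega$. Let $\Es$ be the set of divisors at infinity, on all birational models of $X$, along which $\Omega$ has a simple pole. These are the primitive integral {\em tropical points} of $X$. Let $\deg_E f$ be the order of pole of a function $f$ along $E\in\Es$. Integration over the unitary objects gives a Hermitian scalar product on $\Oc(X)$.

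We prove (Theorem \ref{thm:main}) that there is a set $\Ls$ of functions $\Es\to\ZZ$ and a basis $\{\vt_\ell\}_{\ell\in\Ls}$ of $\Oc(X)$ such that
\[
\deg_E\Bigl(\sum c_\ell\vt_\ell\Bigr)=\max_{c_\ell\neq0}\ell(E)\quad\text{for all }E\in\Es,
\qquad
\vt_\ell\perp\vt_{\ell'}\quad\text{for }\ell'<\ell .
\]
These conditions determine $\Ls$, and determine each $\vt_\ell$ up to a scalar. So the mapping class group permutes the lines $\CC\vt_\ell$. One may think of the elements of $\Ls$ as laminations of type $G$, and of $\ell(E)$ as an intersection number.

\Par{Relation to earlier work.}
The first condition above is called {\em valuative independence}. For theta functions on cluster varieties it is due to Cheung, Magee, Mandel and Muller \cite{CMMM}. The idea of obtaining valuatively independent bases on Calabi--Yau varieties from the flatness of a Rees algebra is due to Blum and Liu \cite{BL}. Our \S\ref{sec:val} follows this idea, and we prove there the version that we need. Removing the triangular ambiguity by orthogonality is modelled on the definition of Macdonald polynomials.

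Compactifications adapted to $\Omega$, and the associated degenerations, have been constructed for $SL_2$ by Arg\"uz and Bousseau \cite{AB} and for punctured surfaces by Su \cite{Su}; see also \cite{Ki} for $SL_3$. Our coordinates in \S\ref{sec:loc} combine twists along a simple closed curve with Deodhar's open cell \cite{De}. They are close to those of Mellit \cite{Me} and of \cite{FG}.

\Par{What is not proved.}
The result falls short of the full duality conjecture of \cite{FG}. We do not identify $\Ls$ with the set of tropical points for the Langlands dual group, and we do not prove that the structure constants are integral or positive. Our basis is not claimed to be the theta basis; it is characterized by orthogonality. Nodal curves with components of genus $0$ or $1$ are not covered.

Notations are collected in the Appendix.

\section{The moduli spaces and their bases}\label{sec:spaces}

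\spara{Local systems.} We start with a known fact.

\begin{prop}\label{prop:comm}
Let $H$ be a simply connected semisimple group and $g\geq2$. The map $H^{2g}\to H$ given by $\prod_{\nu=1}^g[A_\nu,B_\nu]$ is flat, with irreducible fibres.
\end{prop}

\pf By the formula of Frobenius, the fibre over $c\in H(\mathbb F_q)$ has
\[
|H(\mathbb F_q)|^{2g-1}\sum_\chi\chi(c)\chi(1)^{1-2g}
\]
points. By \cite[Thm.~1.1]{LS}, $\sum_{\chi\neq1}\chi(1)^{-2}\to0$ as $q\to\infty$. By Lang--Weil, each fibre has dimension $(2g-1)\dim H$ and only one component of that dimension. No component can have smaller dimension, and an equidimensional map of smooth varieties is flat. \qed

\vskip .2cm
Let $G_0$ be a connected reductive group and $X$ a connected component of $\operatorname{Hom}(\pi_1(C),G_0)/\!\!/G_0$. Choose a central isogeny $G\to G_0$ with $G$ the product of a torus and a simply connected group $G'$. By Proposition \ref{prop:comm}, $X$ is the image of
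\begin{equation}\label{eq:relI}
\Zc=\Bigl\{(A_\nu,B_\nu)\in G^{2g}\ \Big|\ \mu:=\prod_{\nu=1}^g[A_\nu,B_\nu]=z\Bigr\}
\end{equation}
for some central element $z\in G'$.

The variety $X$ is normal and has symplectic singularities \cite[Thm.~A]{Sh}, \cite{HSS}. So its singularities are canonical, and the top power $\Omega$ of Goldman's symplectic form generates its canonical sheaf. Call a representation {\em good} if it is irreducible and its stabilizer in $G_0$ is the centre. On the good locus we have, up to a nonzero constant,
\begin{equation}\label{eq:OmI}
\Omega=\frac{\prod dA_\nu\,dB_\nu}{d\mu\;d\bar g},
\end{equation}
where $d\bar g$ is the Haar form of the adjoint group. This is Witten's theorem that the symplectic volume equals the torsion volume \cite[\S4]{Wi}. It is stated for compact groups, and it extends to $X$ because the unitary representations are Zariski dense (see C below).

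\spara{Microlocal sheaves.}
Let now $C$ be a compact connected nodal curve, with components indexed by $i\in I$. Assume that their normalizations have genera $g_i\geq2$. Order the two branches at each node $x$, and let $s(x),t(x)\in I$ be the components on which they lie. Fix ranks $n_i\geq1$ and numbers $q_i$ with $|q_i|=1$ which are {\em generic}: for $0\leq m_i\leq n_i$, we have $\prod q_i^{m_i}=1$ if and only if $(m_i)=0$ or $(m_i)=(n_i)$. Put
\[
\Bc(n,m)=\{(a,b)\in \operatorname{Mat}_{n\times m}\times\operatorname{Mat}_{m\times n}\mid\det(1+ab)\neq0\},
\quad
\Bc=\prod_x\Bc(n_{t(x)},n_{s(x)}),
\]
\[
N_i=\prod_{t(x)=i}(1+a_xb_x)\prod_{s(x)=i}(1+b_xa_x)^{-1},
\]
the factors being taken in a fixed order. Let $\Zc\subset\Bc\times\prod_iGL_{n_i}^{2g_i}$ be given by
\begin{equation}\label{eq:relII}
\mu_i:=N_i\prod_{\nu=1}^{g_i}[A^i_\nu,B^i_\nu]=q_i,\qquad i\in I .
\end{equation}
Put $G=\prod GL_{n_i}$, $\bar G=G/\Gm$ and $X=\Zc/\!\!/G$. This is the moduli space of modules over the higher genus preprojective algebra of \cite[\S5]{BK}, which describe twisted microlocal sheaves on $C$. When there are no nodes it is the twisted character variety of $GL_n$.

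The map $\mu=(\mu_i)$ takes values in $G_1=\{\prod_i\det=1\}\subset G$. Taking determinants, we see that every point of $\Zc$ is a simple module. So $\bar G$ acts freely on $\Zc$. As $\mu$ is a group-valued moment map \cite[\S6]{BK}, it is a submersion to $G_1$ along $\Zc$. Thus $X$ is smooth and affine, with the nowhere vanishing form
\begin{equation}\label{eq:OmII}
\Omega=\frac{1}{d\mu\;d\bar g}\ \prod dA^i_\nu\,dB^i_\nu\ \prod_x\frac{da_x\,db_x}{\delta_x^{\,n_{s(x)}}},
\qquad \delta_x=\det(1+a_xb_x).
\end{equation}

\begin{prop}\label{prop:irr}
The variety $X$ is nonempty and irreducible.
\end{prop}

\pf The equations $\det N_i=q_i^{n_i}$ say that $(\delta_x)$ lies in a coset $Q$ of the torus $H_1(\Gamma,\Gm)$, where $\Gamma$ is the intersection graph of $C$. The function $\delta_x$ is constant on $Q$ only if $x$ disconnects $C$, and then the constant is not $1$, by genericity. Let $\Bc_Q\subset\Bc$ be the preimage of $Q$. By Proposition \ref{prop:comm}, the projection $\Zc\to\Bc_Q$ is flat with irreducible fibres. The map $\Bc_Q\to Q$ is flat as well. So it is enough to show that the hypersurface $\det(1+ab)=c$ in $\Bc(n,m)$ is irreducible for $c\neq1$.

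Say $n\leq m$. For $a$ of rank $n$, the map $b\mapsto1+ab$ is affine and surjective. So the part of the hypersurface where $a$ has rank $n$ is irreducible. The locus where the rank drops has codimension at least $2$ if $n<m$. If $n=m$, it is an irreducible divisor containing the point $a=0$, so it is not a component of the hypersurface. \qed

\spara{Unitary objects.}
In the situation of A, let $X^u$ be the space of good representations in $X$ with values in a maximal compact subgroup, modulo that subgroup. It is nonempty. Indeed, we can choose $A_1,B_1$ to generate a dense subgroup and solve for $A_g,B_g$, since every element of a compact connected semisimple group is a commutator. The space $X^u$ is a totally real submanifold of $X$ of maximal dimension, and its volume is finite \cite{Wi}.

In the situation of B, call $(a,b)\in\Bc(n,m)$ {\em unitary} if it can be brought, by $U(n)\times U(m)$, to the following form: $a$ and the transpose of $b$ are equal rectangular diagonal matrices, with entries $a_j$ such that the numbers $1+a_j^2$ are distinct, different from $1$ and of modulus $1$. The matrices $1+ab$ and $1+ba$ are then unitary.

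The $GL_n\times GL_m$-orbit of such a pair is determined by the numbers $1+a_j^2$, and its stabilizer is the complexification of its stabilizer in $U(n)\times U(m)$. So the unitary pairs form a totally real submanifold of $\Bc(n,m)$ of maximal dimension.

Let $X^u$ be the space of points of $\Zc$ with all $A^i_\nu$, $B^i_\nu$, $(a_x,b_x)$ unitary, modulo $\prod U(n_i)$. It is nonempty: choose a point of $Q$ with $|\delta_x|=1$ and $\delta_x\neq1$, choose unitary pairs with these determinants, and solve for the commutators. Since $\mu$ is a submersion along $\Zc$, the map $X^u\to X$ is a totally real immersion of maximal dimension. It is semialgebraic with relatively compact image, so $X^u$ has finite volume for $|\Omega|$.

In both situations the image of $X^u$ is Zariski dense in the irreducible variety $X$. Therefore
\begin{equation}\label{eq:scal}
\langle f,f'\rangle=\int_{X^u}f\,\overline{f'}\;|\Omega|
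\end{equation}
is a positive definite Hermitian form on $\Oc(X)$.

By a {\em mapping class} of a nodal curve we mean the class of a homeomorphism of its normalization which preserves each component and is the identity near the preimages of the nodes. Mapping classes act on $X$. They replace the $A^i_\nu,B^i_\nu$ by words in these matrices and in the factors of $N_i$, and they act by such words at the ends of the nodes. So they act on $X^u$ too, as they do in the situation of A.

\spara{Formulations.}
For a prime divisor $E$ on a birational model of $X$ put
\[
a(E)=1+\ord_E\Omega,\qquad \deg_Ef=-\ord_Ef,\qquad \Es=\{E\mid a(E)=0\}.
\]
Functions $\ell:\Es\to\ZZ$ are ordered pointwise. We write $\ell'<\ell$ if $\ell'\leq\ell$ and $\ell'\neq\ell$.

\begin{thm}\label{thm:main}
Let $X$ be one of the varieties described in A and B. There is a unique set $\Ls$ of functions $\Es\to\ZZ$, and a basis $\{\vt_\ell\}_{\ell\in\Ls}$ of $\Oc(X)$, unique up to rescaling its elements, such that:
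\begin{enumerate}
\item[(a)] $\deg_E\bigl(\sum c_\ell\vt_\ell\bigr)=\max\{\ell(E)\mid c_\ell\neq0\}$ for every $E\in\Es$.
\item[(b)] $\langle\vt_\ell,\vt_{\ell'}\rangle=0$ whenever $\ell'<\ell$.
\end{enumerate}
This basis has the following further properties.
\begin{enumerate}
\item[(c)] The mapping class group permutes the lines $\CC\vt_\ell$.
\item[(d)] Each $\ell\in\Ls$ has finitely many elements of $\Ls$ below it. The product $\vt_\ell\vt_{\ell'}$ is a combination of the $\vt_{\ell''}$ with $\ell''\leq\ell+\ell'$.
\item[(e)] For $m\geq1$ we have $m\ell\in\Ls$, and $\vt_{m\ell}$ occurs in $\vt_\ell^m$ with a nonzero coefficient.
\item[(f)] In the toric coordinates of \S\S\ref{sec:loc},\ref{sec:nodal}, the leading exponents of the $\vt_\ell$ in any irrational direction are pairwise distinct.
\end{enumerate}
\end{thm}

\begin{cor}
As a representation of the mapping class group, $\Oc(X)$ is a direct sum, over the orbits in $\Ls$, of representations induced from characters of the stabilizers. \qed
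\end{cor}

\section{Valuative bases}\label{sec:val}

\spara{Formulations.} We isolate the properties of $X$ that will be used.

\begin{Defi}\label{def:adm}
Let $X$ be a normal affine variety with canonical singularities, and $\Omega$ a generator of its canonical sheaf. The pair $(X,\Omega)$ is {\em admissible} if:
\begin{enumerate}
\item[(1)] There is a torus $\TT$ and a dominant, generically finite rational map $\psi:\TT\dashrightarrow X$ such that $\psi^*\Omega$ is translation invariant.
\item[(2)] Every $f\in\Oc(X)$ with $\deg_Ef\leq0$ for all $E\in\Es$ is constant.
\end{enumerate}
\end{Defi}

If a divisor $\tilde E$ over $\TT$ lies above $E$ with ramification index $e$, then $a(\tilde E)=e\,a(E)$. For an invariant form on a torus we have $a\geq0$, with equality exactly for the toric divisors. So (1) implies:
\begin{equation}\label{eq:toric}
\begin{gathered}
a(E)\geq0\text{ for all }E,\\
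\Es\text{ consists of the divisors lying below toric divisors of }\TT .
\end{gathered}
\end{equation}
For a function $\ell:\Es\to\ZZ$ put
\[
F_\ell=\{f\in\Oc(X)\mid\deg_Ef\leq\ell(E)\text{ for all }E\in\Es\},\qquad F_{<\ell}=\sum_{\ell'<\ell}F_{\ell'},
\]
and let $\Ls$ be the set of $\ell$ such that $F_\ell\neq F_{<\ell}$.

\begin{thm}\label{thm:val}
Let $(X,\Omega)$ be admissible. Then each $F_\ell$ is finite-dimensional, and $\dim F_\ell/F_{<\ell}=1$ for $\ell\in\Ls$. Any choice of elements $\vt_\ell\in F_\ell\setminus F_{<\ell}$, $\ell\in\Ls$, is a basis of $\Oc(X)$ with the properties (a), (d), (e), (f) of Theorem \ref{thm:main}.
\end{thm}

\spara{Finite generation.}
Let $X_0$ be a projective closure of $X$. Take a projective log resolution $Y\to X_0$, and let $H$ be the pullback of the hyperplane at infinity. Let $\Delta$ be the reduced simple normal crossing divisor formed by the components of $H$ and the exceptional divisors. The set $\Sigma$ of those components of $\Delta$ which belong to $\Es$ will be called a {\em complete set}. Every finite subset of $\Es$ lies in a complete set.

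For $\ba\in\ZZ^\Sigma$ put $F^\Sigma_\ba=\{f\in\Oc(X)\mid\deg_Ef\leq a_E,\ E\in\Sigma\}$. Introduce variables $\tau_E$, $E\in\Sigma$, and the Rees algebra
\[
\Rc=\bigoplus_{\ba\in\ZZ^\Sigma}F^\Sigma_\ba\,\tau^\ba\ \subset\ \Oc(X)[\tau_E^{\pm1}].
\]

\begin{prop}\label{prop:fg}
If $\Sigma$ is complete, then the spaces $F^\Sigma_\ba$ are finite-dimensional and $\Rc$ is finitely generated.
\end{prop}

\pf We have $K_Y+\Delta\sim J:=\sum_{E\subset\Delta}a(E)E$, and $J\geq0$ by \eqref{eq:toric}. A section of $m(K_Y+\Delta)$ has the form $f\Omega^m$ with $f\in\Oc(X)$. It has poles of order at most $m$ on every birational model, so $\deg_Ef\leq0$ for all $E\in\Es$, and $f$ is constant. Thus $K_Y+\Delta$ has Iitaka dimension $0$.

Since $X$ has canonical singularities, each component of $\Delta$ occurs in $J$ or in $H$. Let $H'$ be a general member of the free and big linear system $|H|$. For a small rational $\varepsilon>0$ put
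\[
\Delta'=\Delta-\varepsilon(J+H)+\varepsilon H'.
\]
Then $(Y,\Delta')$ is klt, $\Delta'$ is big, and $K_Y+\Delta'\sim_\QQ(1-\varepsilon)J$. By \cite[Thm.~1.2, Cor.~3.9.2]{BCHM}, such a pair has a $\QQ$-factorial log terminal model $\phi:Y\dashrightarrow\bar X$, on which $K_{\bar X}+\phi_*\Delta'$ is semiample. Having Iitaka dimension $0$, this divisor is $\QQ$-linearly trivial. Hence $K_Y+\Delta'$ is $\QQ$-linearly equivalent to an effective divisor whose components are exactly the divisors contracted by $\phi$. That divisor must be $(1-\varepsilon)J$.

So the prime divisors on $\bar X$ are those of $X$ together with the elements of $\Sigma$. Therefore
\[
F^\Sigma_\ba=H^0\Bigl(\bar X,\sum_{E\in\Sigma}a_EE\Bigr),
\]
which is finite-dimensional. Write $\phi_*\Delta'\sim_\QQ L+D$ with $L$ ample and $D$ effective. For small $\delta>0$, the boundary $(1-\delta)\phi_*\Delta'+\delta D$ makes $\bar X$ a klt log Fano variety. By \cite[Cor.~1.3.2]{BCHM}, $\bar X$ is a Mori dream space. So the ring of sections of any finite collection of divisors on it is finitely generated. \qed

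\spara{The Rees algebra is free.}
We recall a theorem of Ambro and Fujino \cite{Am}, \cite[Thm.~9.1]{Fu}: for a log canonical (lc) pair, an intersection of lc centres is a union of lc centres, and any union of lc centres is seminormal. It follows that the {\em scheme-theoretic} intersection of two unions $W,W'$ of lc centres is reduced. Indeed, gluing $W$ and $W'$ along their reduced intersection gives a finite bijective map to $W\cup W'$ which is trivial on residue fields. By seminormality it is an isomorphism.

\begin{prop}\label{prop:free}
Let $\Sigma$ be complete. Then $\Rc$ is a free graded module over $\CC[\tau_E]$, and the ring $\Rc/(\tau_E,\ E\in\Sigma)$ is reduced.
\end{prop}

\pf For $E\in\Sigma$ define a valuation of $\Oc(X)[\tau^{\pm1}]$ by
\[
w_E\Bigl(\sum f_\ba\tau^\ba\Bigr)=\min_\ba\,(a_E+\ord_Ef_\ba).
\]
The ring $\Rc$ is cut out by the inequalities $w_E\geq0$, so $V=\operatorname{Spec}\Rc$ is normal. The ideal $\tau_E\Rc$ is given by $w_E>0$, so it is prime. Thus $\Dc_E=\{\tau_E=0\}$ is a prime Cartier divisor, with valuation $w_E$. The complement of $\bigcup\Dc_E$ is $X\times\Gm^\Sigma$.

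Consider the form $\tilde\Omega=\Omega\wedge\bigwedge_Ed\log\tau_E$. It has logarithmic poles on $Y\times(\mathbb P^1)^\Sigma$, hence at most simple poles on every birational model. The valuation $w_E$ is obtained by blowing up $E\times\{\tau_E=0\}$, an intersection of two polar divisors, so $\tilde\Omega$ has a simple pole along $\Dc_E$. Therefore the divisor of $\tilde\Omega$ on $V$ is $-\sum\Dc_E$, and the pair $(V,\sum\Dc_E)$ is lc.

Number these divisors $\Dc_1,\dots,\Dc_k$. Being Cartier, they give lc pairs $(V,\Dc_1+\dots+\Dc_j)$ for all $j$. By induction and the theorem recalled above, the scheme $W_j=\Dc_1\cap\dots\cap\Dc_j$ is a reduced union of lc centres of the $j$th pair. None of these centres lies in $\Dc_{j+1}$, for otherwise the next pair would not be lc. So $\tau_{j+1}$ is not a zero divisor on $W_j$. Thus $\tau_1,\dots,\tau_k$ is a regular sequence, and $W_k$ is reduced.

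Each $\deg_E$ takes finitely many values on the finite-dimensional space $F^\Sigma_\ba$. So there are only finitely many $\ba'\leq\ba$ with $F^\Sigma_{\ba'}\neq0$, and the graded Nakayama lemma applies. Homogeneous lifts of a basis of $\Rc/(\tau)$ therefore generate $\Rc$ over $\CC[\tau]$. Since the sequence is regular, $\operatorname{Tor}_1^{\CC[\tau]}(\Rc,\CC)=0$. So the module $R$ of relations satisfies $R=(\tau)R$, and it vanishes by the same lemma. \qed

\spara{Proof of Theorem \ref{thm:val}.}
Call a basis of a subspace $S\subset\Oc(X)$ {\em adapted} to $E$ if each of the spaces $\{f\in S\mid\deg_Ef\leq a\}$ is spanned by a part of this basis. Equivalently, $\deg_E$ of any linear combination is the maximum of $\deg_E$ over the basis elements which occur in it.

Let $\{e_j\tau^{\ba_j}\}$ be a basis of $\Rc$ over $\CC[\tau]$. Then $\{e_j\}$ is a basis of $\Oc(X)$, and $F^\Sigma_\ba$ is spanned by the $e_j$ with $\ba_j\leq\ba$. So $\{e_j\}$ is adapted to all $E\in\Sigma$.

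Fix a complete set $\Sigma_0$ and put $S=F^{\Sigma_0}_\ba$. Applying the above to complete sets containing $\Sigma_0$, we find that for any finite subset of $\Es$ the space $S$ has a basis adapted to all its elements. A subspace of dimension $r$ is spanned by a part of a basis if and only if it contains $r$ of the basis vectors. So being adapted to $E$ is a Zariski closed condition on the variety of bases of $S$. This variety is Noetherian. Hence $S$ has a basis $e_1,\dots,e_n$ adapted to {\em all} $E\in\Es$. Put $\ell_j(E)=\deg_Ee_j$.

\begin{lem}\label{lem:lead}
The leading exponents of $\psi^*e_1,\dots,\psi^*e_n$ in any irrational direction $\xi$ are pairwise distinct. The functions $\ell_1,\dots,\ell_n$ are pairwise distinct.
\end{lem}

\pf Suppose that $e_i$ and $e_j$, $i\neq j$, have the same leading exponent. For a suitable $c\neq0$ the leading terms cancel in $e_i-ce_j$. Let $\xi'$ be an integral vector whose direction is close to that of $\xi$. The three functions have the same leading terms for $\xi'$ as for $\xi$, so $\deg_{\xi'}(e_i-ce_j)<\deg_{\xi'}e_i$. By \eqref{eq:toric}, $\deg_{\xi'}$ restricts to a positive multiple of some $\deg_E$, $E\in\Es$. This contradicts the choice of the basis.

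For all such $\xi'$, the number $\deg_{\xi'}e_j$ is the pairing of $\xi'$ with the leading exponent of $e_j$. So $\ell_j$ determines this exponent, which gives the second statement. \qed

\vskip .2cm
Every $F_\ell$ lies in some space $S$ as above, so it is finite-dimensional. It is spanned by the $e_j$ with $\ell_j\leq\ell$, and $F_{<\ell}$ is spanned by the $e_j$ with $\ell_j<\ell$. By the lemma, $F_\ell/F_{<\ell}$ has dimension $1$ if $\ell$ is one of the $\ell_j$, and is zero otherwise.

Any elements $\vt_{\ell_j}\in F_{\ell_j}\setminus F_{<\ell_j}$ are therefore related to the $e_j$ by an invertible matrix which is triangular for our partial order. For each $E$ and $a$, the set $\{\ell_j\mid\ell_j(E)\leq a\}$ is closed under passing to smaller elements. So the $\vt_{\ell_j}$ again form a basis of $S$ adapted to all $E$. Since the spaces $S$ exhaust $\Oc(X)$, we get a basis with property (a). Property (d) follows from (a), and (f) is Lemma \ref{lem:lead}.

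To prove (e), note that $\vt_\ell^m\in F_{m\ell}$. Suppose that $\vt_\ell^m\in F_{<m\ell}$. Choose a complete set $\Sigma$ such that each of the finitely many $\ell'\in\Ls$ with $\ell'<m\ell$ differs from $m\ell$ on $\Sigma$. By (a), the elements $\vt_{\ell'}\tau^{\ell'|_\Sigma}$, $\ell'\in\Ls$, form a basis of $\Rc$ over $\CC[\tau]$. So $\vt_\ell\tau^{\ell|_\Sigma}$ is nonzero in $\Rc/(\tau)$, while its $m$th power is zero. This contradicts Proposition \ref{prop:free}. Hence $m\ell\in\Ls$ and $\vt_\ell^m\notin F_{<m\ell}$. \qed

\section{Toric coordinates for local systems}\label{sec:loc}

In this section $G$ is a connected reductive group with simply connected derived group $G'$. We use the Lie-theoretic notation of the Appendix.

\spara{Coordinates on $U$.}
Fix a reduced word $(i_1,\dots,i_M)$ for $w_0$ and put $w=\dot s_{i_1}\cdots\dot s_{i_M}$. Recall that $w^2$ is central and $w^4=1$.

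\begin{lem}\label{lem:corner}
There is an open embedding $c:\Gm^M\to U$ such that
\[
c(a)\,w\in U^-\eta(a)\,U,\qquad \eta(a)=\prod_j\alpha_{i_j}^\vee(a_j),\qquad dc=\pm\rho(\eta(a))\,d\log a .
\]
Conjugation by $T$ multiplies each $a_j$ by a character.
\end{lem}

\pf The formula $cw=x_{i_1}(b_1)\dot s_{i_1}\cdots x_{i_M}(b_M)\dot s_{i_M}$ defines coordinates $b_j$ on $U$. They are weight vectors for $T$, and $dc=\pm\prod db_j$.

Suppose that the product of the first $j-1$ factors $x(b)\dot s$ equals $\bar u\,k\,u\in U^-TU$, and put $i=i_j$. Write $u\,x_i(b_j)=x_i(a_j)u'$, with $u'$ in the unipotent radical of the $i$th minimal parabolic. Then $a_j-b_j$ depends only on $b_1,\dots,b_{j-1}$, and $a_j$ has the same weight as $b_j$. For $a_j\neq0$ we have
\[
x_i(a_j)\dot s_i=y_i(a_j^{-1})\,\alpha_i^\vee(a_j)\,x_i(-a_j^{-1}).
\]
Also $\dot s_i^{-1}u'\dot s_i\in U$. So the next partial product lies in $U^-k\,\alpha_i^\vee(a_j)U$. Finally, $\prod db_j=\prod da_j$ and $\rho(\eta(a))=\prod a_j$. \qed

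\vskip .2cm
All simple coroots occur in $\eta$. So $\eta:\Gm^M\to T'$ is a split surjection.

\spara{Products of commutators.}
For $\by=(A_\nu,B_\nu)_{\nu<g}\in G^{2g-2}$ put $P(\by)=\prod_{\nu<g}[A_\nu,B_\nu]$. Let $m=4g-4$ and $\SSS=T^{2g-2}\times(\Gm^M)^m$. Define a split surjection
\[
\kappa:\SSS\longrightarrow T',\qquad
\kappa(k_1,\dots,k_{2g-2};a^1,\dots,a^m)=\prod_j k_j\,w_0(k_j)^{-1}\prod_j\eta(a^j).
\]

\begin{prop}\label{prop:S}
For $N\in U^-TU$ there is an open embedding $\SSS\to G^{2g-2}$, depending regularly on $N$, on whose image
\[
N\,P(\by)\in U^-\,[N]_0\,\kappa\;U,\qquad d\by=\pm\rho(\kappa)\,d\log .
\]
Simultaneous conjugation of $N$ and $\by$ by $T$ acts on $\SSS$ by translations. For $N=1$, the $U$-conjugates of any fibre of $\kappa$ are dense in $G^{2g-2}$.
\end{prop}

\pf An element $x$ of the open Bruhat cell is uniquely written as $l(x)\,w\,k(x)\,r(x)$ with $l,r\in U$ and $k\in T$. We have $dx=2\rho(k)\,dl\,dk\,dr$ and
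\[
l(x^{-1})=r(x)^{-1},\qquad r(x^{-1})=l(x)^{-1},\qquad k(x^{-1})=w_0(k(x))^{-1}w^{-2}.
\]
Let $x,x'$ be two such elements, and suppose that $c=r(x)l(x')$ satisfies $cw\in U^-TU$. Then $xx'$ lies in the open cell,
\begin{equation}\label{eq:cocycle}
k(xx')=k(x)\,[cw]_0\,k(x'),
\end{equation}
and $l(x)^{-1}l(xx')$ depends only on $k(x)$ and $c$.

Write $P(\by)=x_1\cdots x_m$, the letters being $A_1,B_1,A_1^{-1},B_1^{-1},\dots$. Put $x_0=wN$, so that $k(x_0)=[N]_0$. We start with the coordinates $l,k,r$ of the $2g-2$ entries of $\by$ and change them in three steps. The $k$'s are kept, and give the factor $T^{2g-2}$ of $\SSS$.

First, put $c^0_j=r(x_{j-1})l(x_j)$ for $1\leq j\leq m$. For a block $ABA^{-1}B^{-1}$ preceded by a letter with $r=r_0$, these elements are
\[
r_0\,l(A),\qquad r(A)\,l(B),\qquad r(B)\,r(A)^{-1},\qquad l(A)^{-1}r(B)^{-1}.
\]
They determine successively $l(A)$, $r(B)$, $r(A)$, $l(B)$, by translations and inversions. So the $c^0_j$ can replace the $l$'s and $r$'s, with Jacobian $\pm1$.

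Second, put $c_j=r(x_{j-1})\,l(x_j\cdots x_m)$. Then $c_m=c^0_m$. For $j<m$, the element $c_j$ is $c_j^0$ multiplied by a function of $k(x_j)$ and $c_{j+1}$, defined when $c_{j+1}w\in U^-TU$. The Jacobian is again $1$.

Third, put $c_j=c(a^j)$ as in Lemma \ref{lem:corner}. This defines the open embedding. By \eqref{eq:cocycle} we get $k(wNP)=[N]_0\kappa$, since the factor $w^{-2}$ occurs an even number of times. This is the first formula. The second follows from Lemma \ref{lem:corner} and the identity $\rho(k\,w_0(k)^{-1})=2\rho(k)$.

Conjugation by $s\in T$ conjugates the $c_j$ and sends $k$ to $w_0(s)ks^{-1}$. So it acts by translations.

Let $N=1$. Conjugation by $u\in U$ replaces $c_1$ by $uc_1$, and does not change the $k$'s or $c_2,\dots,c_m$. On a fibre of $\kappa$ the latter coordinates take all their values, because $\eta(a^1)$ can be any element of $T'$. This proves the last statement. \qed

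\spara{The last handle.}
Let $G_1$ be a connected subgroup with $G'\subset G_1\subset G$, and let $z\in G_1$ be central. Let $\Yc$ be a smooth $G$-variety with an invariant volume form $dy$ and an equivariant map $\pi:\Yc\to G_1$. Consider the variety
\[
\{(A,B,y)\in G\times G\times\Yc\mid\mu:=[A,B]\,\pi(y)=z\}.
\]
Let $\bar G$ be the quotient of $G$ by the central subgroup acting trivially on $\Yc$, and let $\bar T$ be the image of $T$. Where $\mu$ is a submersion and $\bar G$ acts freely, the quotient has the volume form $\Omega=dA\,dB\,dy/(d\mu\,d\bar g)$.

For $t\in T^{\rm rs}$, the formulas
\begin{equation}\label{eq:v}
v=u^{-1}tut^{-1},\qquad\bar v=t\bar ut^{-1}\bar u^{-1}
\end{equation}
define automorphisms of the varieties $U$ and $U^-$. Put $\Yc_z=\pi^{-1}(U^-zU)$. For $y\in\Yc_z$ define $v,\bar v$ by $\pi(y)=\bar v^{-1}v^{-1}z$, and then $u,\bar u$ by \eqref{eq:v}. Put
\[
\psi(t,h,y)=(t,\ u\bar uh,\ u\cdot y),\qquad (t,h,y)\in T^{\rm rs}\times T\times\Yc_z .
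\]

\begin{prop}\label{prop:handle}
The map $\psi$ is $T$-equivariant, for the trivial action on $t$ and $h$, and takes values in $\{\mu=z\}$. Wherever $\Omega$ is defined,
\[
\psi^*\Omega=\pm\,dt\,dh\,\frac{dy}{d[\pi]_0\;d\bar s},
\]
where $d\bar s$ is the Haar form of $\bar T$.
\end{prop}

\pf Let $A=t$ and $B=u\bar uh$, with $u,\bar u$ arbitrary, and replace $y$ by $u\cdot y$. A direct computation gives
\[
u^{-1}\mu\,u=v\,\bar v\,\pi(y).
\]
This proves the first statement.

By Weyl's integration formula, restricting to $A=t$ and dividing by $\bar T$ in place of $\bar G$ replaces $dA$ by $\prod_\alpha(1-\alpha(t))\,dt$, the product being over all roots. Further, $dB=du\,d\bar u\,dh$. From \eqref{eq:v} we find
\[
dv\,d\bar v=\pm\prod_\alpha(1-\alpha(t))\,du\,d\bar u .
\]
So the two products cancel, and the volume form becomes $\pm dt\,dh\,dv\,d\bar v\,dy$.

Since $z$ is central, conjugating $\mu$ does not change $d\mu$ along $\{\mu=z\}$. Write $\pi(y)=\bar p\,p_0\,p\in U^-TU$. Then $\mu$ is conjugate to $(pv)(\bar v\bar p)p_0$. Therefore $d\mu=d(pv)\,d(\bar v\bar p)\,dp_0$, and dividing by it eliminates $v$ and $\bar v$. \qed

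\spara{Local systems.}
The relation \eqref{eq:relI} can be written as $[A_g,B_g]P(\by)=z$. We apply Proposition \ref{prop:handle} with $\Yc=G^{2g-2}$, $\pi=P$ and $G_1=G'$. By Proposition \ref{prop:S} with $N=1$, the variety $\Yc_z$ contains the coset $\kappa^{-1}(z)\subset\SSS$, on which $T$ acts by translations. Let $\YY$ be the quotient of this coset by $T$. After choosing a base point, it is a torus.

\begin{prop}\label{prop:chart}
The morphism $\psi:T^{\rm rs}\times T\times\YY\to X$ is dominant and generically finite, and $\psi^*\Omega$ is an invariant form on the torus $\TT=T\times T\times\YY$.
\end{prop}

\pf A very general element of $G^{2g-2}$ generates a Zariski dense subgroup. So the last statement of Proposition \ref{prop:S} shows that a general point of $\TT$ gives a good representation. There $\Omega$ is given by \eqref{eq:OmI}. We have $[\pi]_0=\kappa$ and $d\by=\pm\rho(\kappa)\,d\log$, and $\rho(\kappa)$ is constant on our coset. By Proposition \ref{prop:handle}, $\psi^*\Omega$ is a nonzero invariant form of top degree. Since $X$ is irreducible, $\psi$ is dominant and generically finite. \qed

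\section{Toric coordinates for microlocal sheaves}\label{sec:nodal}

For a matrix $Z\in GL_n$ let $\varrho(Z)$ be the product of its leading principal minors of orders $1,\dots,n-1$. On the diagonal torus, $\varrho$ is a character extending $\rho$. For $Z\in U^-TU$ we have $\varrho(Z)=\varrho([Z]_0)$.

\spara{One node.}

\begin{lem}\label{lem:node}
There is an open torus in $\Bc(n,m)$ on which $1+ab$ and $(1+ba)^{-1}$ lie in $U^-TU$, their diagonal parts are monomials, and
\[
\frac{da\,db}{\det(1+ab)^m}=\pm\,\varrho(1+ab)\,\varrho\bigl((1+ba)^{-1}\bigr)\,d\log .
\]
The function $\det(1+ab)$ is one of the coordinates. The diagonal matrices of $GL_n\times GL_m$ act on this torus by translations.
\end{lem}

\pf Let $D_{ij}$ be the principal minor of $\left(\begin{smallmatrix}1&-a\\ b&1\end{smallmatrix}\right)$ formed with the first $i$ indices of $\CC^n$ and the last $j$ indices of $\CC^m$. Thus $D_{i0}=D_{0j}=1$ and $D_{nm}=\det(1+ab)$. The leading principal minors of $1+ab$ are the $D_{im}$. Those of $(1+ba)^{-1}$ are the $D_{nj}/D_{nm}$.

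Denote by $a_{ij}$ and $b_{ij}$ the entries joining the $i$th index of $\CC^n$ with the $j$th index of $\CC^m$, counted from the end. The Desnanot--Jacobi identity gives
\[
D_{ij}D_{i-1,j-1}=D_{i-1,j}D_{i,j-1}+P_{ij}Q_{ij},
\]
where $P_{ij}$ and $Q_{ij}$ are, up to sign, minors of the same matrix, of the form
\[
P_{ij}=D_{i-1,j-1}\,a_{ij}+\cdots,\qquad Q_{ij}=D_{i-1,j-1}\,b_{ij}+\cdots .
\]
The omitted terms involve only entries with indices $(i',j')\neq(i,j)$ such that $i'\leq i$ and $j'\leq j$. So arbitrary nonzero values of the $P_{ij}$ and $D_{ij}$ determine $a$ and $b$ inductively. This defines the open torus. Modulo the differentials of the earlier entries,
\[
da_{ij}\wedge db_{ij}=\frac{D_{ij}}{D_{i-1,j-1}}\ d\log P_{ij}\wedge d\log D_{ij}.
\]
The product of these coefficients is $D_{nm}\prod_{i<n}D_{im}\prod_{j<m}D_{nj}$, which gives the formula. All minors are weight vectors for the diagonal matrices. \qed

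\spara{Several nodes.}
Let $G=\prod GL_{n_i}$ and $N=(N_i)$, as in \S\ref{sec:spaces}B.

\begin{lem}\label{lem:nodes}
There is an open torus in $\Bc$ on which $N\in U^-TU$, the map $[N]_0$ is a homomorphism, and
\[
\prod_x\frac{da_x\,db_x}{\delta_x^{\,n_{s(x)}}}=\pm\varrho(N)\,d\log .
\]
The $\delta_x$ are among its coordinates, and $T$ acts on it by translations.
\end{lem}

\pf Write $N_i=Z_1\cdots Z_k$, with one factor for each branch of a node lying on the $i$th component. The group $GL_{n_i}$ acts on $\Bc$ at each of these branches separately. This action conjugates the corresponding factor and leaves all other factors unchanged. It preserves the volume form and the $\delta_x$.

Suppose that $Z_1\cdots Z_{j-1}=\bar u\,d\,u\in U^-TU$. Change the variables by letting $u$ act at the $j$th branch. The new factor is $Z'_j=uZ_ju^{-1}$, and $Z_1\cdots Z_j=\bar u\,d\,Z_j'\,u$. If $Z'_j\in U^-TU$, we get $[Z_1\cdots Z_j]_0=d\,[Z'_j]_0$.

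The function $u$ is invariant under the action at the $j$th branch. So this change of variables is invertible. Its differential is that of the action of a fixed element, composed with the identity plus an operator of square zero. So it preserves the volume form. It also commutes with $T$.

After doing this for all $i$ and $j$, we have $[N_i]_0=\prod_j[Z'_j]_0$. It remains to apply Lemma \ref{lem:node} to the new variables at each node. \qed

\begin{prop}\label{prop:chart2}
Let $X$ be as in \S\ref{sec:spaces}B. There is a torus $\YY$ and a morphism $\psi:T^{\rm rs}\times T\times\YY\to X$ with the properties stated in Proposition \ref{prop:chart}.
\end{prop}

\pf Since $q_i$ is central, \eqref{eq:relII} can be written as $[A^i_{g_i},B^i_{g_i}]\,N_i\,P(\by_i)=q_i$. We apply Proposition \ref{prop:handle} with
\[
\Yc=\Bc\times\prod_iGL_{n_i}^{2g_i-2},\qquad \pi=(N_iP(\by_i))_{i\in I},\qquad z=(q_i).
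\]
Lemma \ref{lem:nodes}, and Proposition \ref{prop:S} for each $i$, give an open torus in $\Yc$ on which $T$ acts by translations and
\[
[\pi]_0=[N]_0\,\kappa,\qquad dy=\pm\varrho([N]_0)\rho(\kappa)\,d\log=\pm\varrho([\pi]_0)\,d\log .
\]
The homomorphism $[\pi]_0$ maps onto $T\cap G_1$. Indeed, $\kappa$ maps onto $T'$, and the $\delta_x$ account for the determinants because $\Gamma$ is connected. Let $\YY$ be the quotient by $T$ of a connected component of the fibre of $[\pi]_0$ over $z$. By Proposition \ref{prop:handle}, $\psi^*\Omega$ is a nonzero invariant form of top degree. We conclude by Proposition \ref{prop:irr}. \qed

\section{Construction of the basis}

\spara{Bounded functions.}

\begin{prop}\label{prop:adm}
For the varieties of \S\ref{sec:spaces}A,B, the pair $(X,\Omega)$ is admissible.
\end{prop}

\pf Condition (1) of Definition \ref{def:adm} is given by Propositions \ref{prop:chart} and \ref{prop:chart2}. To check (2), let $f\in\Oc(X)$ satisfy $\deg_Ef\leq0$ for all $E\in\Es$.

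The function $\psi^*f$ is a Laurent polynomial on $T\times\YY$ with coefficients in $\Oc(T^{\rm rs})$. By \eqref{eq:toric}, its degree with respect to every cocharacter of $T\times\YY$ is at most $0$. So it depends only on $t$. Hence $f$ is algebraic over the field generated by the class functions of $A_g$. In the nodal case we use here, and below, the last handles of all the components at once.

Consider the substitution which replaces the last two pairs $p_{g-1}=(A_{g-1},B_{g-1})$ and $p_g=(A_g,B_g)$ by $p_g$ and $c^{-1}p_{g-1}c$, where $c=[A_g,B_g]$. It preserves the product of the commutators, and it preserves the Haar form up to sign. So it is an automorphism of $X$ which permutes $\Es$. Using it, we see that $f$ is also algebraic over the field generated by the class functions of $A_{g-1}$. The pullbacks of these functions under $\psi$ depend only on the factor $\YY$. Thus $\psi^*f$ is a function of $t$ which is algebraic over $\CC(\YY)$. It is therefore constant. \qed

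\spara{Proof of Theorem \ref{thm:main}.}
By Proposition \ref{prop:adm}, Theorem \ref{thm:val} applies. For $\ell\in\Ls$, let $\CC\vt_\ell$ be the orthogonal complement of $F_{<\ell}$ in $F_\ell$ with respect to \eqref{eq:scal}. This gives a basis with the properties (a), (b), (d), (e), (f).

For any basis satisfying (a), the space $F_\ell$ is spanned by the basis elements with indices at most $\ell$. So its set of indices is $\Ls$, and (b) determines the lines. This proves uniqueness.

Let $\phi$ be an automorphism of $X$, and write $\phi^*\Omega=f\Omega$. This form has at most simple poles on every model, so $f$ is constant by Definition \ref{def:adm}(2). Hence $\phi$ permutes $\Es$ and $\Ls$. If $\phi$ is a mapping class, it acts on $X^u$. Since $X^u$ has finite volume, $|f|=1$, and $\phi$ preserves \eqref{eq:scal}. Property (c) now follows from uniqueness. \qed

\begin{ex}[(Simple closed curves)]
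Let $G_0=G$ be simply connected, so that $z=1$. Let $\chi_\lambda$ be the irreducible character with highest weight $\lambda$, and let $\ell$ be the function $E\mapsto\deg_E\chi_\lambda(A_g)$.

If $f\in F_\ell$, then $\psi^*f$ depends only on $t$, as in the proof of Proposition \ref{prop:adm}. So $f$ is algebraic over the ring $\Oc(T)^W$ of class functions of $A_g$. Restriction to the representations with $A_g\in T$ and all other generators trivial is a retraction of $\Oc(X)$ onto $\Oc(T)^W$. It is injective on the subring of algebraic elements, so $f\in\Oc(T)^W$.

By \eqref{eq:toric}, the space $F_\ell$ is then spanned by the $\chi_{\lambda'}(A_g)$ with $\lambda'$ in the convex hull of $W\lambda$. Therefore $\ell\in\Ls$, and up to a scalar
\[
\vt_\ell=\chi_\lambda(A_g)+\text{lower characters of }A_g .
\]
So each nonseparating simple closed curve, coloured by a dominant weight, is an element of $\Ls$. The corresponding basis element is a polynomial in the holonomy along that curve.
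\end{ex}

\section{Further directions}

\spara{Langlands duality.}
In the spirit of \cite{FG}, one expects a bijection, equivariant for the mapping class group, between $\Ls$ and the integral tropical points of the character variety of the Langlands dual group. The numbers $\ell(E)$ should then be symmetric in the two groups. Theorem \ref{thm:main}(f) embeds $\Ls$ into a lattice for each choice of coordinates, but we have not determined the image.

\spara{Positivity.}
By Theorem \ref{thm:val}, any valuatively independent basis differs from ours by a triangular transformation. It would be interesting to find one with nonnegative integral structure constants, and to lift it to the skein algebra.

\spara{Components of small genus.}
The assumption $g_i\geq2$ was used only in \S\ref{sec:spaces} and in checking admissibility. Theorem \ref{thm:val} applies to any other moduli space of microlocal sheaves which is admissible. For curves with rational components, this would give such bases for the multiplicative quiver varieties of \cite{CBS}.

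\appendix
\section{Notations and conventions.}

Varieties are over $\CC$. Two prime divisors on birational models of a variety are identified if they define the same valuation. We put $\deg_E0=-\infty$. The terms canonical, klt, lc and lc centre are used as in \cite{KM}.

The Haar form of a unimodular group with coordinate $x$ is denoted by $dx$. The invariant form of a torus is also denoted by $d\log$. Signs and nonzero constant factors in volume forms play no role. If $\mu$ is a submersion to a group, $\alpha/d\mu$ is the Gelfand--Leray form induced by a volume form $\alpha$ on a fibre. If a group $\bar G$ acts freely and preserves $\alpha$, then $\alpha/d\bar g$ is the form on the quotient obtained by contracting with a basis of the Lie algebra.

For a cocharacter $\xi$ of a torus $\TT$ and a nonzero Laurent polynomial $f$, the number $\deg_\xi f$ is the maximum of $\langle\xi,m\rangle$ over the exponents $m$ of $f$. It extends additively to rational functions. A real cocharacter is {\em irrational} if its coordinates are linearly independent over $\QQ$. The maximum is then attained at a single exponent, the {\em leading exponent}. For a quotient of Laurent polynomials we take the difference of the leading exponents.

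For a reductive group $G$ we fix a maximal torus $T$ and opposite maximal unipotent subgroups $U,U^-$ normalized by it. We put $T'=T\cap G'$, and $T^{\rm rs}$ is the set where no root takes the value $1$. The Weyl group is $W$, with longest element $w_0$. The sum of the positive roots is the character $2\rho$ of $T$. When $G'$ is simply connected, $\rho$ is a character of $T'$. For a simple root $\alpha_i$, the elements $x_i(a)$, $y_i(a)$, $\dot s_i$ are the images of
\[
\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\a&1\end{pmatrix},\qquad\begin{pmatrix}0&-1\\1&0\end{pmatrix}
\]
under the corresponding map $SL_2\to G$. For $x\in U^-TU$ we denote by $[x]_0$ its component in $T$. Finally, $[A,B]=ABA^{-1}B^{-1}$.

\begin{thebibliography}{CMMM}

\bibitem[AB]{AB} H. Arg\"uz, P. Bousseau. Log Calabi--Yau compactifications of $SL(2,\CC)$ character varieties. arXiv:2608.10918.

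\bibitem[Am]{Am} F. Ambro. Quasi-log varieties. {\em Proc. Steklov Inst. Math.} {\bf 240} (2003), 214--233.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan. Existence of minimal models for varieties of log general type. {\em J. Amer. Math. Soc.} {\bf 23} (2010), 405--468.

\bibitem[BK]{BK} R. Bezrukavnikov, M. Kapranov. Microlocal sheaves and quiver varieties. {\em Ann. Fac. Sci. Toulouse Math.} {\bf 25} (2016), 473--516.

\bibitem[BL]{BL} H. Blum, Y. Liu. Valuative independence for Calabi--Yau varieties. Preprint, 2026.

\bibitem[CBS]{CBS} W. Crawley-Boevey, P. Shaw. Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem. {\em Adv. Math.} {\bf 201} (2006), 180--208.

\bibitem[CMMM]{CMMM} M.-W. Cheung, T. Magee, T. Mandel, G. Muller. Valuative independence and cluster theta reciprocity. Preprint, 2025.

\bibitem[De]{De} V. Deodhar. On some geometric aspects of Bruhat orderings I. {\em Invent. Math.} {\bf 79} (1985), 499--511.

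\bibitem[FG]{FG} V. Fock, A. Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. {\em Publ. Math. IH\'ES} {\bf 103} (2006), 1--211.

\bibitem[Fu]{Fu} O. Fujino. Fundamental theorems for the log minimal model program. {\em Publ. RIMS} {\bf 47} (2011), 727--789.

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel, M. Kontsevich. Canonical bases for cluster algebras. {\em J. Amer. Math. Soc.} {\bf 31} (2018), 497--608.

\bibitem[GS]{GS} A. Goncharov, L. Shen. Quantum geometry of moduli spaces of local systems and representation theory. arXiv:1904.10491.

\bibitem[HSS]{HSS} H.-C. Herbig, G. Schwarz, C. Seaton. When does the zero fiber of the moment map have rational singularities? {\em Geom. Topol.} {\bf 28} (2024).

\bibitem[Ki]{Ki} S. Y. Kim. Compactification of $SL(3,\CC)$-character varieties of surfaces via skein algebras. arXiv:2608.30217.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori. {\em Birational Geometry of Algebraic Varieties.} Cambridge Univ. Press, 1998.

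\bibitem[LS]{LS} M. Liebeck, A. Shalev. Character degrees and random walks in finite groups of Lie type. {\em Proc. London Math. Soc.} {\bf 90} (2005), 61--86.

\bibitem[Me]{Me} A. Mellit. Cell decompositions of character varieties. arXiv:1905.10685.

\bibitem[MS]{MS} J. March\'e, C.-L. Simon. Valuations on the character variety: Newton polytopes and residual Poisson bracket. {\em Geom. Topol.} {\bf 28} (2024).

\bibitem[Sh]{Sh} C. Shu. Singularities of character varieties. arXiv:2412.03436.

\bibitem[Su]{Su} T. Su. Log Calabi--Yau compactifications of relative character varieties. arXiv:2611.39056.

\bibitem[SW]{SW} A. Sikora, B. Westbury. Confluence theory for graphs. {\em Algebr. Geom. Topol.} {\bf 7} (2007), 439--478.

\bibitem[Wi]{Wi} E. Witten. On quantum gauge theories in two dimensions. {\em Comm. Math. Phys.} {\bf 141} (1991), 153--209.

\end{thebibliography}
\end{document}
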